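\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=30mm]{geometry}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{G_{\rm ad}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Fr}{{\rm Fr}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Gal}{{\rm Gal}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remk}[thm]{Remark}

\begin{document}
\title{A reciprocity law\\ for the finite simple quotients of triangle groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

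\textbf{Abstract}
Let $T=T_{a,b,c}$ be a hyperbolic triangle group. By a theorem of Macbeath, congruences decide whether ${\rm PSL}_2(q)$ is a quotient of $T$. We prove that a law of the same form holds for every Lie type $X$, twisted or not. The modulus is explicit, and the law is valid for all powers of all primes $p\nmid abc$ exceeding a constant which depends only on $X$. The main step is to show that, for every simple algebraic group $G$, every irreducible component of $\Hom(T,G)$ is defined over a cyclotomic field. It also follows that rigid $G$-local systems on the punctured sphere with quasi-unipotent local monodromy have abelian trace fields, as was known for ${\rm GL}_n$ by work of Katz.

\section{Introduction}

Let $a\le b\le c$ be positive integers with $1/a+1/b+1/c<1$, and let
$$T=T_{a,b,c}=\langle x,y,z: x^a=y^b=z^c=xyz=1\rangle .$$
It is an old problem to decide which finite simple groups are quotients of $T$. The case of the \emph{Hurwitz groups}, the finite quotients of $T_{2,3,7}$, has received the most attention.

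The model for an answer is Macbeath's theorem \cite{Mac}. For $p\ne7$, the group ${\rm PSL}_2(p^\ell)$ is Hurwitz if and only if either $\ell=1$ and $p\equiv\pm1\pmod 7$, or $\ell=3$ and $p\not\equiv\pm1\pmod 7$. Equivalently, $\F_{p^\ell}$ must be a residue field of the abelian number field $\Q(\cos 2\pi/7)$. Exact answers have since been found for several other families of small rank, by means of explicit matrices or character tables; see for instance \cite{Mal,TV,Mar}.

For arbitrary types, Larsen, Lubotzky and Marion \cite{LLM,LLM2} approached the problem through representation varieties. They call $T$ \emph{saturated} with quotients of an untwisted type $X$ if there is an $e$ such that the groups $X(p^{e\ell})$, $\ell\ge1$, are quotients of $T$ for all large $p$, and one can take $e=1$ for a set of primes of positive density. They prove saturation for all pairs $(T,X)$ outside an explicit list. As they point out, the method bounds neither $e$ nor the excluded primes, and it leaves the remaining prime powers undecided. Character estimates have since given explicit sufficient conditions, for example for exceptional types when $abc$ is prime to $30$ \cite{LST}, as well as asymptotic counts of homomorphisms \cite{LTT}.

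For a general finitely presented group there is no law like Macbeath's. By \cite{BMS}, for $p>3$ the group ${\rm PSL}_3(p)$ is a quotient of ${\rm SL}_3(\Z[\sqrt[3]2])$ exactly when $2$ is a cube modulo $p$, and this is not a congruence condition. The goal of this paper is to show that triangle groups always obey such a law.

By a \emph{Lie type} $X$ we mean a simply connected Chevalley group $G$ with irreducible root system, together with a graph automorphism $\gamma$ of order $1$, $2$ or $3$. For $q=p^\ell$ we put $F=\gamma\Fr_p^\ell$, and $X(q)$ denotes $G(\overline\F_p)^F$ modulo its center. We write $d$ for the determinant of the Cartan matrix. Our main result is the following.

\begin{thm}\label{t:main}
For every Lie type $X$ there is a constant $p_0=p_0(X)$ with the following property. Let $T=T_{a,b,c}$ be any hyperbolic triangle group, and put
$$M=120\,d\cdot{\rm lcm}(a,b,c).$$
There exist subsets $R_0,R_1,\dots,R_t$ of $(\Z/M)^\times$ and subfields $K_1,\dots,K_t$ of $\Q(\zeta_M)$ such that, for every power $q$ of a prime $p>p_0$ not dividing $abc$, the group $X(q)$ is a quotient of $T$ if and only if either
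\begin{enumerate}[(a)]
\item $q \bmod M$ lies in $R_0$, or
\item for some $i\ge1$, $q\bmod M$ lies in $R_i$ and $\F_q$ is a residue field of $K_i$.
\end{enumerate}
\end{thm}

The quotients in (a) come from representations which can be deformed, and those in (b) from rigid ones. Note that $p_0$ does not depend on $(a,b,c)$, and that $q$ may be small compared with $abc$.

\begin{cor}\label{c:main}
Keep this notation, and consider only primes greater than $p_0$ which do not divide $abc$.
\begin{enumerate}[(i)]
\item If $p\equiv p'\pmod M$, then for every $\ell\geq 1$, $X(p^\ell)$ is a quotient of $T$ if and only if $X(p'^{\,\ell})$ is.
\item Let $X$ be untwisted. If $T$ is saturated with quotients of type $X$, then $X(q)$ is a quotient of $T$ whenever $q\equiv1\pmod M$. If it is not, then $X(p^\ell)$ can be a quotient of $T$ only when $\ell$ divides the order of $p$ modulo $M$.
\end{enumerate}
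\end{cor}

So in the definition of saturation one can always take $e=\varphi(M)$ and exclude only the primes up to $\max(p_0,c)$. The last assertion is an explicit form, for these primes, of Marion's conjecture that a rigid triple allows only finitely many $\ell$. That conjecture was proved in \cite{LLM,JLM}.

Theorem \ref{t:main} rests on a geometric statement which holds in all characteristics. For a tuple $C=(C_1,\dots,C_r)$ of conjugacy classes of $G$ over an algebraically closed field $k$, let
$$V(C)=\{(g_1,\dots,g_r)\in C_1\times\dots\times C_r: g_1\cdots g_r=1\}.$$
Let $S$ be a split maximal torus of $G$, and choose $s_i\in S(k)$ conjugate to the semisimple parts of the elements of $C_i$. We call the values $\chi(s_i)$, $\chi\in X^*(S)$, the \emph{eigenvalues} of $C$.

\begin{thm}\label{t:comp}
Let $K\subset k$ be generated over the prime field by all $60$th roots of $-1$ and of the eigenvalues of $C$. Then every irreducible component of $V(C)$ is stable under ${\rm Aut}(k/K)$.
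\end{thm}

\begin{cor}\label{c:rigid}
Let $k=\C$, and suppose that the conjugation orbit of $(g_1,\dots,g_r)$ is open in $V(C)$. Then the trace of every element of $\langle g_1,\dots,g_r\rangle$ in every representation of $G$ lies in $K$. In particular, if the $g_i$ are quasi-unipotent, these traces generate an abelian extension of $\Q$.
\end{cor}

For irreducible tuples in ${\rm GL}_n$ this follows from Katz's theorem that a locally rigid tuple is determined by its conjugacy classes \cite{Ka}. That uniqueness fails for other groups. For those, cohomologically rigid irreducible local systems were known to be integral \cite{KP} and motivic \cite{Fa}.

Counting points with the Frobenius formula does not give Theorem \ref{t:comp}. A point count detects the components of largest dimension, and these may consist of reducible representations. We use instead that \emph{every} component contributes to some cohomology group, and we control the cohomology groups one at a time. In \S\ref{s:cells} we add invariant flags and cut the resulting variety into pieces defined by binomial equations. This adapts the decomposition which Mellit \cite{Me} used for generic ${\rm GL}_n$-character varieties, and which goes back to Deodhar \cite{De}. In \S\ref{s:fields} we remove the flags by Springer theory, as Letellier \cite{Le} did for ${\rm GL}_n$. Point counts for general $G$ and generic classes can be found in \cite{KNWG}.

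To make $p_0$ independent of $(a,b,c)$, we show in \S\ref{s:char} that the number of relevant components depends only on multiplicative relations among the eigenvalues. In characteristic zero, linearity statements of this kind are due to Simpson, Budur--Wang \cite{BW} and Esnault--Kerz \cite{EK}; our proof is by counting in finite groups. Theorem \ref{t:main} is deduced in \S\ref{s:proof}.

Let us also say what is not done here. We do not list the sets $R_i$, and we give no numerical value for $p_0$. Theorem \ref{t:main} does not cover the characteristics $p\le p_0$, and in particular not the Suzuki and Ree groups. For $p$ dividing $abc$, see Remark \ref{r:div}.

\section{A cell decomposition}\label{s:cells}

We regard $G$ as a group scheme over $\Z$, with Borel subgroup $B=SU$, Weyl group $W$ and root subgroups $x_\alpha$. For a simple root $\alpha$ let $n_\alpha=x_\alpha(1)x_{-\alpha}(-1)x_\alpha(1)$. These elements generate the Tits group, which meets $S$ in the subgroup generated by the $\alpha^\vee(-1)$. We choose in it a representative $\dot w$ of each $w\in W$. Cohomology has coefficients in $E=\Q_\lambda$, for a prime $\lambda$ invertible on the base.

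\begin{lem}\label{l:sixty}
If $L\subset X_*(S)$ is generated by coroots, then the torsion subgroup of $X_*(S)/L$ is killed by $60$.
\end{lem}

\begin{proof}
The coroots lying in $\Q L$ form a parabolic subsystem $\Psi$. Since $X_*(S)$ is the coroot lattice, the torsion subgroup in question is $\Z\Psi/L$. A character of this group is an element $t$ of the maximal torus $\Hom(\Z\Psi,\C^\times)$ of the adjoint group with root system $\Psi$, and the connected centralizer of $t$ is semisimple. Each simple component of $t$ is therefore conjugate to the exponential of a vertex of the fundamental alcove. Its order is $1$ or a coefficient of a highest root, hence at most $6$.
\end{proof}

Let $R$ be a field or a discrete valuation ring, and let $s=(s_1,\dots,s_r)\in S(R)^r$. Put
$$\tilde G_s=\prod_{i=1}^r\{(g_i,h_iB)\in G\times G/B: h_i^{-1}g_ih_i\in s_iU\}.$$
This scheme is smooth over $R$, and the projection $\pi\colon\tilde G_s\to G^r$ is proper. Let $\tilde V_s\subset\tilde G_s$ be defined by $g_1\cdots g_r=1$. Let $\Theta\subset R^\times$ be the group generated by $-1$ and the $\chi(s_i)$.

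\begin{defn}
A \emph{binomial scheme} is a subscheme of some $\Gm^n$ over $R$ defined by equations $z_j^{d_j}=\theta_j$, for $j$ in a subset of $\{1,\dots,n\}$, and by finitely many equations $\theta=1$. Here $d_j\mid60$ and $\theta_j,\theta\in\Theta$.

The \emph{cellular} schemes form the smallest class which contains the binomial schemes, contains the total space of any torsor under a split unipotent group over one of its members, and contains $Y$ whenever it contains a closed subscheme of $Y$ and its complement.
\end{defn}

\begin{prop}\label{p:cells}
The scheme $\tilde V_s$ is cellular.
\end{prop}

\begin{proof}
Let $\tilde N\subset N_G(S)(R)$ be generated by the Tits group and the $s_i$. Every character of $S$ takes values in $\Theta$ on $\tilde N\cap S(R)$. Say that two points $hU$, $h'U$ of $G/U$ are in relative position $n\in\tilde N$ if $h^{-1}h'\in UnU$. For $n_1,\dots,n_m,n\in\tilde N$, let $Y(n_1,\dots,n_m;n)$ be the scheme of chains $y_0,\dots,y_m$ in $G/U$ such that $y_0=U$, $y_m=nU$, and $y_{j-1},y_j$ are in relative position $n_j$.

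\emph{Step 1: the chain schemes are cellular.} Multiplication $Un'U\times^U Un''U\to Un'n''U$ is an isomorphism when the lengths add. So we may break each $n_j$ into simple factors and an element of $S$, move the elements of $S$ to the right, and absorb them in $n$. Thus we may assume $n_j=n_{\alpha_j}^{-1}$ with $\alpha_j$ simple.

We build a chain backwards from its end. Let $\alpha=\alpha_m$ and let $w\in W$ be the image of $n$. The possible points $y_{m-1}$ are $nx_\alpha(t)n_\alpha U$ with $t\in\mathbb A^1$. For invertible $t$ we have
$$x_\alpha(t)n_\alpha=x_{-\alpha}(t^{-1})\,\alpha^\vee(-t)\,x_\alpha(-t^{-1}).$$
Hence $y_{m-1}=un'U$ with $u\in U$, where
$$(u,n')=\begin{cases}
(nx_\alpha(t)n^{-1},\ nn_\alpha)&\text{if }w\alpha>0,\\
(1,\ nn_\alpha)&\text{if }w\alpha<0,\ t=0,\\
(nx_{-\alpha}(t^{-1})n^{-1},\ n\alpha^\vee(-t))&\text{if }w\alpha<0,\ t\ne0.
\end{cases}$$
Translation by $u^{-1}$ identifies the chains ending at $y_{m-1}$ with those ending at $n'U$. The case distinction depends on $n$ only through $w$, so we can repeat the procedure with $n'$, which now depends on the parameter $t$.

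After $m$ steps, $Y$ has been cut into pieces of the form
$$\mathbb A^{i}\times\{z\in\Gm^{j}: n_0\,\beta_1^\vee(z_1)\cdots\beta_j^\vee(z_j)=1\},$$
where $n_0\in\tilde N$ and $\beta_1,\dots,\beta_j$ are roots. Such a piece is empty unless $n_0\in S$. In that case put the map $\Z^j\to X_*(S)$ given by the coroots into Smith normal form. By Lemma \ref{l:sixty}, the second factor becomes a binomial scheme.

\emph{Step 2: reduction to chains.} Over a Schubert cell for the last flag, $\tilde V_s$ is the product of that cell with the scheme of tuples $(g_i,h_iB)_{i<r}$ satisfying $h_i^{-1}g_ih_i\in s_iU$ and $g_1\cdots g_{r-1}\in s_r^{-1}U$. Stratify the latter by the Schubert cells containing the $h_iB$. On the stratum indexed by $w_1,\dots,w_{r-1}$ we can write uniquely
$$h_iB=u_i\dot w_iB,\qquad g_i=u_i\dot w_is_iv_i\dot w_i^{-1}u_i^{-1},\qquad u_i\in U\cap\dot w_iU^-\dot w_i^{-1},\quad v_i\in U.$$
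Put $f_i=g_1\cdots g_i$ and
$$y_{2i-1}=f_{i-1}u_i\dot w_iU,\qquad y_{2i}=f_iU=f_{i-1}u_i\dot w_is_iv_i\dot w_i^{-1}U.$$
This defines a morphism from the stratum to
$$Y(\dot w_1,\,s_1\dot w_1^{-1},\,\dots,\,\dot w_{r-1},\,s_{r-1}\dot w_{r-1}^{-1};\ s_r^{-1}).$$
Suppose a chain is given and $(u_j,v_j)$ has been chosen for $j<i$. Then $y_{2i-1}$ determines $u_i$, and the $v_i$ which give $y_{2i}$ form a torsor under $U\cap\dot w_i^{-1}U\dot w_i$. So the morphism is a composite of torsors under split unipotent groups, and Step 1 applies.
\end{proof}

\begin{cor}\label{c:tate}
\begin{enumerate}[(i)]
\item If $R=K$ is a field containing the $60$th roots of all elements of $\Theta$, then every composition factor of the Galois module $H^i_c(\tilde V_{s,\overline K},E)$ is of the form $E(-j)$.
\item If $R$ is a discrete valuation ring of residue characteristic $p>5$, and $s$ has finite order prime to $p$, then the higher direct images with compact support of $E$ under $\tilde V_s\to{\rm Spec}\,R$ are lisse.
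\end{enumerate}
\end{cor}

\begin{proof}
Both properties pass through the long exact sequence of a closed subscheme. A torsor under a split unipotent group only shifts and twists cohomology. So it suffices to consider a binomial scheme. In (i), its reduced subscheme is a disjoint union of split tori. In (ii), each $\theta\in\Theta$ is a root of unity of order prime to $p$, so $\theta-1$ is zero or a unit. The scheme is then empty, or the product of a split torus and a finite \'etale scheme.
\end{proof}

\section{Fields of definition of the components}\label{s:fields}

We identify $C$ with the subvariety $C_1\times\dots\times C_r$ of $G^r$, and write $\delta$ for the dimension of the fibers of $\pi$ over $C$. Let $O\subset G^r$ be the complement of $\overline C\setminus C$, so that $C$ is closed in $O$. The map $\pi^{-1}(C)\to C$ is flat, by homogeneity. Restriction to $C$ followed by integration along the fibers gives a morphism
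$$\textstyle\int\colon R\pi_*E\to E_C(-\delta)[-2\delta]$$
of complexes on $O$.

\begin{lem}\label{l:springer}
The morphism $\int$ has a section in each of the following cases.
\begin{enumerate}[(a)]
\item The base is an algebraically closed field, and $C_i$ is any class with semisimple part $s_i$.
\item The base is a discrete valuation ring, $s$ has finite order invertible in it, and $C_i$ is the class of $s_i$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $H$ be the centralizer of $s$ in $G^r$. It is a connected reductive group, since $G$ is simply connected.

(a) For unipotent $u\in H$, the fiber of $\pi$ over $su$ is the variety of Borel subgroups of $H$ containing $u$. Its dimension is $\frac12(\dim Z_H(u)-{\rm rank}\,H)$ in every characteristic \cite[II.10]{Sp}. Hence $2\delta=\dim\tilde G_s-\dim C$ for each of the finitely many classes $C$ in the image of $\pi$. That is, $\pi$ is semismall and every class is a relevant stratum. By the decomposition theorem for such maps \cite{BM}, the complex $(R^{2\delta}\pi_*E)|_C[-2\delta]$ is a direct summand of $R\pi_*E$ on $O$, compatibly with restriction to $C$. The local system $(R^{2\delta}\pi_*E(\delta))|_C$ is the permutation module on the components of the fibers. The sum of its basis vectors is an invariant section with nonzero integral.

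(b) Here $C=G^r/H$ is smooth and closed in $G^r$, being an open and closed part of the smooth scheme of elements of the given finite order \cite[XI]{SGA}. Its preimage $\tilde C=G^r/(B^r\cap H)$ is smooth, of codimension $\delta$ in $\tilde G_s$, and is a bundle over $C$ whose fiber is the flag variety of $H$. The normal bundle of $\tilde C$ is associated with ${\rm Lie}(U^r\cap H)$, so its Euler number along a fiber is $\pm|W_H|\ne0$. Pullback to $\tilde C$ followed by the Gysin map is therefore a section up to a nonzero scalar.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:comp}]
The field $K$ is finitely generated and $s\in S(K)^r$. There are finitely many classes with a given semisimple part, so the classes and the components of $V(C)$ are defined over $\overline K$, and we may take $k=\overline K$.

Replace $C$ by the union of its conjugates under $\Gal(\overline K/K)$. These have the same dimension, so each is open and closed in the union, and Lemma \ref{l:springer}(a) still provides a section $\iota$ of $\int$. Fix $e$, and let $\mathcal Z$ be the set of $e$-dimensional irreducible components of $V(C)$.

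For $Z\in\mathcal Z$, take the $(e+\delta)$-dimensional cycle of $\pi^{-1}(Z)$ and form its closure in $\tilde V_s$. Integration over this cycle is a linear functional
$$t_Z\colon H^{2e+2\delta}_c(\tilde V_s,E(e+\delta))\to E,$$
and $Z\mapsto t_Z$ is Galois equivariant.

We claim that the $t_Z$ are linearly independent. Let $Z^\circ$ be the complement in $Z$ of all other components of $V(C)$. It is open in $V(C)$. Restrict $\iota$ to the locus $g_1\cdots g_r=1$ in $O$. By proper base change we obtain, omitting twists,
$$E=H^{2e}_c(Z^\circ)\longrightarrow H^{2e}_c(V(C))\xrightarrow{\ \iota\ }H^{2e+2\delta}_c(\tilde V_s\cap\pi^{-1}(O))\longrightarrow H^{2e+2\delta}_c(\tilde V_s).$$
Let $c_Z$ be the image of $1$. The cycle defining $t_{Z'}$ restricts on $\pi^{-1}(O)$ to the cycle of $\pi^{-1}(Z')$. So $t_{Z'}(c_Z)$ can be computed by integrating first along the fibers and then over $Z'$. As $\int\circ\,\iota$ is the identity, the result is $1$ if $Z'=Z$ and $0$ otherwise. This proves the claim.

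Thus the permutation module $E[\mathcal Z]$ embeds in the dual of $H^{2e+2\delta}_c(\tilde V_s,E(e+\delta))$. By Corollary \ref{c:tate}(i), its composition factors are powers of the cyclotomic character. That character has infinite order, since $K$ is finitely generated, whereas the action on $E[\mathcal Z]$ factors through a finite group. So all composition factors are trivial, and the action on $\mathcal Z$ is trivial.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:rigid}]
The closure of the orbit is an irreducible component of $V(C)$. The trace of a fixed word in a fixed representation is a function defined over $\Q$ which is constant on this component. Its value is therefore fixed by ${\rm Aut}(\C/K)$.
\end{proof}

\section{Independence of the characteristic}\label{s:char}

From now on $p_0\ge\max(5,d)$ is a constant depending only on $G$ and $r$, which will be enlarged finitely many times. All fields have characteristic $0$ or greater than $p_0$. We write $\Ga$ for the adjoint group and $\fg$ for its Lie algebra.

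We need the following theorem of Larsen and Pink \cite[Theorem 0.5]{LP}.

\begin{thm}\label{t:lp}
There is a representation of $\Ga$ over $\Z$ with the following property. Let $k$ be algebraically closed, and let $\Gamma\subset\Ga(k)$ be a finite subgroup such that every $\Gamma$-invariant subspace of this representation over $k$ is $\Ga$-invariant. Then $k$ has positive characteristic, and
$(\Ga^{F'})^{\rm der}\subset\Gamma\subset\Ga^{F'}$
for some Frobenius map $F'$.
\end{thm}

Let $\Lambda$ be a finite set of dominant weights of $\Ga$ which is stable under graph automorphisms and contains the highest root and the highest weights of the constituents of this representation over $\Q$. For $p_0$ large, the weights in $\Lambda$ are restricted, their Weyl modules $L_\mu$ are simple, and the representation of Theorem \ref{t:lp} is a direct sum of such modules.

\begin{defn}
A subgroup of $G(k)$ is \emph{general} if it spans the algebra $\prod_{\mu\in\Lambda}{\rm End}(L_\mu)$. A tuple is general if the subgroup it generates is. We write $\cU(C)$ for the set of general tuples in $V(C)$, and $\cU_s\subset V_s$ for $\cU(C)\subset V(C)$ when $C_i$ is the class of $s_i$.
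\end{defn}

Being general is an open condition on $G^r$ over $\Z[1/p_0!]$. Theorem \ref{t:lp} applies to the image in $\Ga$ of any finite general subgroup. Conversely, $G^F$ is general for every Frobenius map $F$, because restricted simple modules remain simple and pairwise non-isomorphic on $G^F$ \cite[\S13]{St}.

The next lemma is Weil's computation \cite{We}.

\begin{lem}\label{l:smooth}
The variety $\cU(C)$ is smooth of pure dimension $\dim G+D(C)$, where
$$D(C)=\sum_i\dim C_i-2\dim G,$$
and $\Ga$ acts on it with trivial stabilizers. In the situation of Lemma \ref{l:springer}(b), $\cU_s$ is smooth over the base.
\end{lem}

\begin{proof}
A linear form which kills the image of the differential of the product map $C\to G$ at $(g_i)$ is fixed by all the $g_i$ in the coadjoint representation. At a general tuple that representation is irreducible, so the product map is smooth there. An element of $\Ga$ centralizing a general tuple acts on $\fg$ as a scalar and preserves the bracket, so it is trivial.
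\end{proof}

For a geometric point $s$ of $S^r$, let $n(s)$ be the number of irreducible components of $\cU_s$. The pairs $(s,g)$ with $g\in\cU_s$ form a constructible subset of $S^r\times G^r$. So $n$ is a constructible function on the scheme $S^r$ over $\Z[1/p_0!]$, by \cite[IV 9.7.8]{EGA}.

Every point of a torus over $\overline\F_p$ has finite order. Hence $\hat\Z^\times$ acts on these points by $s\mapsto s^e$.

\begin{lem}\label{l:power}
We have $n(s^e)=n(s)$ for all $s\in S^r(\overline\F_p)$ and $e\in\hat\Z^\times$.
\end{lem}

\begin{proof}
Let $H$ be a finite group and $A_1,\dots,A_r$ unions of conjugacy classes of $H$. The Frobenius character formula gives the number of tuples in $\prod A_i$ with product $1$. Replacing each $A_i$ by $A_i^e$ applies a Galois automorphism to this rational number, and so does not change it. By M\"obius inversion over the subgroups of $H$, the same is true of the number of such tuples which generate $H$.

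Take $q$ with $s\in S^r(\F_q)$, let $A_i$ be the intersection of $H$ with the class of $s_i$, and sum over all general subgroups $H$ of $G(\F_q)$. We get $|\cU_s(\F_q)|=|\cU_{s^e}(\F_q)|$ for all such $q$. Both varieties are equidimensional, so the lemma follows from the Lang--Weil estimate.
\end{proof}

\begin{lem}\label{l:linear}
Let $A$ be a split torus over $\Z[1/N]$ and $Y\subset A$ a constructible set. Suppose that $Y(\overline\F_p)$ is stable under $\hat\Z^\times$ for almost all $p$. Then, after inverting finitely many more primes, $Y$ is a Boolean combination of kernels of characters of $A$.
\end{lem}

\begin{proof}
By a \emph{top component} of a fiber of $Y$ we mean a geometric irreducible component of its closure of maximal dimension. By a \emph{coset} we mean a translate of a subtorus.

\emph{Step 1: for almost all $p$, each top component $Z$ over $\overline\F_p$ is a coset.} Let $p$ be odd and let $Z$ be defined over $\F_q$. By Lang--Weil, the points of $Z\cap Y$ over the fields $\F_{q^j}$ with $j$ odd are dense in $Z$. Their $2$-primary parts lie in the finite group $A(\F_q)$, so a dense set of them have the same $2$-primary part $\tau$. Let $e\in\hat\Z^\times$ have component $1$ at the prime $2$ and component $2$ at all other primes. On our dense set, $x^e=\tau^{-1}x^2$. Hence some translate of $[2]Z$ is again a top component.

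There are finitely many top components. So for some $i\ge0$, the variety $Z'=[2^i]Z$ has the property that $[m]Z'$ is a translate of $Z'$, for some power $m>1$ of $2$.

Such a $Z'$ is a coset. To see this, divide by its stabilizer, so that the stabilizer becomes trivial, and embed the resulting torus, of dimension $n$ say, in $\mathbb P^n$. Then $[m]^{-1}[m]Z'$ is a union of $m^n$ distinct translates of $Z'$, while its degree is $m^{n-\dim Z'}\deg Z'$. So $\dim Z'=0$ in the quotient. Finally, $Z$ is a component of $[2^i]^{-1}Z'$, so it too is a coset.

\emph{Step 2: each top component $Z$ over $\overline\Q$ is a torsion coset.} For almost all $p$, the top components in characteristic $p$ are the reductions of those in characteristic $0$, and their stabilizers have the same dimensions. By Step 1, $Z=\tau H$ for a subtorus $H$ and some $\tau\in(A/H)(\overline\Q)$.

Reduce modulo a prime above $p$. An element $e\in\hat\Z^\times$ permutes each $A(\F_q)$, and maps $Y\cap\tau H$ onto $Y\cap\tau^eH$. Counting points shows that $\tau^eH$ is a top component as well. So the $\hat\Z^\times$-orbit of the reduction of $\tau$ has bounded size, and this reduction has bounded order. Since this holds for almost all $p$, the point $\tau$ has finite order.

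\emph{Step 3.} Let $Y_0$ be the preimage in $A$ of the set of generators of $\langle\tau\rangle$. It is a Boolean combination of kernels of characters. Over $\overline\Q$ it is the union of the Galois conjugates of $Z$, all of which are top components of $Y$. The symmetric difference of $Y$ and $Y_0$ satisfies the hypothesis of the lemma, and its generic fiber has smaller dimension or fewer top components. By induction we reach a constructible set with empty generic fiber, and such a set lies over finitely many primes.
\end{proof}

Let $\cO$ be the strict henselization of $\Z_{(p)}$, and let $f\colon\cU\to{\rm Spec}\,\cO$ be smooth of relative dimension $e$. Given a component $Z$ of the special fiber, delete the other components of that fiber, and take the connected component of what remains which contains $Z$. It is normal and has a section, so its generic fiber is geometrically irreducible. This defines a map
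$${\rm sp}\colon\pi_0(\cU_{\overline\F_p})\to\pi_0(\cU_{\overline\Q}).$$
The stalks of $R^{2e}f_!E(e)$ have these two sets as bases, and the cospecialization map between the stalks is the linear extension of ${\rm sp}$.

\begin{thm}\label{t:char}
For $p_0$ large enough in terms of $G$ and $r$, the following assertions hold.
\begin{enumerate}[(i)]
\item There are finitely many characters $\psi_j$ of $S^r$ such that $n(s)$ depends only on the set $\{j:\psi_j(s)=1\}$, and not on the characteristic.
\item If $p>p_0$ and $s\in S(\cO)^r$ has finite order prime to $p$, then ${\rm sp}$ is a bijection for $\cU=\cU_s$.
\end{enumerate}
\end{thm}

\begin{proof}
For (i), apply Lemma \ref{l:linear} to the level sets of $n$, using Lemma \ref{l:power}.

In (ii), each $\psi_j(s)$ is a root of unity of order prime to $p$, so it equals $1$ if and only if its reduction does. By (i), the source and target of ${\rm sp}$ have the same number of elements. It remains to prove injectivity. Consider the commutative square
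$$\begin{array}{ccc}
H^{2e}_c(\cU_{s,\overline\F_p})&\longrightarrow&H^{2e}_c(V_{s,\overline\F_p})\\
\downarrow&&\downarrow\\
H^{2e}_c(\cU_{s,\overline\Q})&\longrightarrow&H^{2e}_c(V_{s,\overline\Q})
\end{array}$$
whose vertical maps are cospecializations. The top map is injective, as one sees by integrating over the closures of the components of $\cU_{s,\overline\F_p}$. By Lemma \ref{l:springer}(b) and proper base change, the compactly supported direct images for $V_s$ are, up to shift and twist, direct summands of those for $\tilde V_s$. They are therefore lisse by Corollary \ref{c:tate}(ii), and the right-hand map is an isomorphism. So the left-hand map is injective, and hence so is ${\rm sp}$.
\end{proof}

\section{Proof of the reciprocity law}\label{s:proof}

We first decide which components contain a generating tuple. Let $p>p_0$ and work over $\overline\F_p$. As $p>3$, every Frobenius map of $\Ga$ has the form $F'={\rm Int}(g)\gamma'\Fr_p^{f}$ with $\gamma'$ a graph automorphism. We call $f$ its \emph{level}.

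The traces of $(\Ga^{F'})^{\rm der}$ on $\fg$ generate $\F_{p^f}$. Indeed, they lie in that field because $F'$ defines an $\F_{p^f}$-structure on $\fg$. They lie in no proper subfield because the first $f$ Frobenius twists of $\fg$ are pairwise non-isomorphic simple modules for this group \cite[\S13]{St}.

Fix $q=p^\ell$ and $F=\gamma\Fr_p^\ell$, and identify $X(q)$ with $(\Ga^F)^{\rm der}$.

\begin{lem}\label{l:subfield}
Let $g\in(G^F)^r$ be a general tuple whose image $\bar g$ in $\Ga^r$ does not generate $X(q)$. Then $\bar g$ is fixed by a Frobenius map $F'$ with $F'^j=F$ for some $j\ge2$.
\end{lem}

\begin{proof}
Take $F'$ from Theorem \ref{t:lp}. Then $(\Ga^{F'})^{\rm der}\subset X(q)$, so by the remark on traces the level of $F'$ is $\ell/j$ for some integer $j$. Now $F'^j$ and $F$ differ by an automorphism of the algebraic group $\Ga$ which fixes $\bar g$. This automorphism acts on $\fg$ as a scalar, so it is trivial. If $j=1$, then $\bar g$ generates $X(q)$.
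\end{proof}

Let $\Omega$ be the finite group of automorphisms of $G^r$ generated by the graph automorphisms, acting diagonally, and by multiplication by central tuples $(z_1,\dots,z_r)$ with $z_1\cdots z_r=1$. It permutes the components of the varieties $\cU(C)$, and it is normalized by $\Fr_p$. Call a component of $\cU(C)$ \emph{rigid} if $D(C)=0$. By Lemma \ref{l:smooth}, a rigid component is a single $\Ga$-orbit, and for any other component $D(C)>0$.

\begin{prop}\label{p:gen}
Let $p_0$ be large enough in terms of $G$ and $r$. Let $C$ be any tuple of classes and $Z$ an $F$-stable component of $\cU(C)$.
\begin{enumerate}[(i)]
\item If $Z$ is not rigid, then the image of some point of $Z^F$ generates $X(q)$.
\item If $Z$ is rigid, this holds if and only if $\ell$ is the least positive integer $f$ with $\Fr_p^f(Z)\in\Omega Z$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Put $D=D(C)\ge1$. The conjugacy classes of $G$, and hence the varieties $Z$, have complexity bounded in terms of $G$ and $r$. All implied constants below therefore depend only on $G$ and $r$. By Lang--Weil,
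$$|Z^F|=(1+O(q^{-1/2}))\,q^{\dim G+D}.$$

We bound the number of points described in Lemma \ref{l:subfield}. Fix $j\ge2$ dividing $\ell$. By Lang's theorem, two maps $F'$ with $F'^j=F$ and the same $\gamma'$ are conjugate under $\Ga$, and a conjugating element commutes with $F$. So the number of $F'$ with $F'^j=F$ is $O(q^{(1-1/j)\dim G})$.

Each $F'$ is induced by an $\F_{q^{1/j}}$-structure on the vector space ${\rm End}(\fg)^r\supset\Ga^r$. A subvariety of that space of bounded degree and dimension $\dim G+D$, whether defined over $\F_{q^{1/j}}$ or not, contains $O(q^{(\dim G+D)/j})$ rational points. We apply this to the closure of the image of $Z$; the map from $Z$ to its image has fibers of size at most $d^r$.

The number of points of $Z^F$ which fail to generate is thus
$$O\Bigl(\sum_{j\mid\ell,\ j\ge2}q^{\dim G+D/j}\Bigr)=O(q^{\dim G+D/2}),$$
since the terms are distinct powers of $p$. This is less than $|Z^F|$ once $p_0$ is large.

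(ii) By Lang's theorem there is a point $g\in Z^F$. Let $f$ be the least integer in question. It divides $\ell$, since $Z$ is $F$-stable.

If $f<\ell$, then for some graph automorphism $\gamma'$ the map $\gamma'\Fr_p^f$ sends $\bar g$ to a conjugate of itself. So all adjoint traces of $\langle\bar g\rangle$ lie in $\F_{p^f}$, and $\bar g$ does not generate $X(q)$. This applies to every $g\in Z^F$.

Conversely, suppose that $\bar g$ does not generate, and take $F'$ and $j\ge2$ from Lemma \ref{l:subfield}. Two tuples with product $1$ and the same image in $\Ga^r$ differ by a central tuple with product $1$. Hence $\Fr_p^{\ell/j}(Z)\in\Omega Z$, and $f<\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Take $r=3$. Let $\cU$ be the scheme over $\Z[1/(p_0!M)]$ of general triples $(x,y,z)$ in $G$ such that $xyz=1$ and $x^a$, $y^b$, $z^c$ are central. The entries of such a triple have order dividing $d\cdot{\rm lcm}(a,b,c)$. So over $\overline\Q$, and over the ring $\cO$ attached to any prime $p>p_0$ not dividing $abc$, the scheme $\cU$ is a finite disjoint union of schemes $\cU_s$.

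Let $\Pi=\pi_0(\cU_{\overline\Q})$. Each element of $\Pi$ is dense in an irreducible component of some $V_s$. By Theorem \ref{t:comp}, the action of $\Gal(\overline\Q/\Q)$ on $\Pi$ therefore factors through
$$\Gal(\Q(\zeta_M)/\Q)=(\Z/M)^\times.$$
Write $\sigma_n$ for the action of $n\in(\Z/M)^\times$. It commutes with $\gamma$ and normalizes the action of $\Omega$.

Let $Z_1,\dots,Z_t$ be the rigid elements of $\Pi$, and put
\begin{align*}
R_0&=\{n:\gamma\sigma_n\text{ fixes some nonrigid element of }\Pi\},\\
R_i&=\{n:\gamma\sigma_n(Z_i)=Z_i\}\qquad(1\le i\le t).
\end{align*}
Let $K_i$ be the fixed field of the subgroup $\{n:\sigma_n(Z_i)\in\Omega Z_i\}$.

Now let $p>p_0$ be prime to $abc$. By Theorem \ref{t:char}(ii), ${\rm sp}$ identifies $\pi_0(\cU_{\overline\F_p})$ with $\Pi$. This identification preserves dimensions and commutes with $\Omega$. Since $\cU$ is defined over $\Z_{(p)}$, it carries $\Fr_p$ to $\sigma_p$.

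An epimorphism $T\to X(q)$ lifts to a triple in $G^F$ with product $1$. This triple generates $G^F$ modulo the center, so it is general. It is thus an $F$-fixed point of $\cU$, and the unique component containing it is $F$-stable. Conversely, a point of $\cU^F$ whose image generates $X(q)$ defines an epimorphism $T\to X(q)$.

By Proposition \ref{p:gen}, such a point exists on a nonrigid component exactly when $q\bmod M\in R_0$. It exists on $Z_i$ exactly when $q\bmod M\in R_i$ and $\ell$ is the order of $\sigma_p$ in $\Gal(K_i/\Q)$. That order is the residue degree of $p$ in $K_i$, so the last condition says that $\F_q$ is a residue field of $K_i$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
Conditions (a) and (b) of Theorem \ref{t:main} depend only on $\ell$ and $p\bmod M$, which gives (i).

For (ii), let $\gamma=1$. If $\Pi$ has a nonrigid element, then $1\in R_0$. So $X(q)$ is a quotient whenever $q\equiv1\pmod M$, and $T$ is saturated. Otherwise $R_0$ is empty, and (b) forces $\ell$ to divide the order of $p$ modulo $M$. In that case $T$ is not saturated.
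\end{proof}

\begin{remk}\label{r:div}
Let $p>p_0$ divide $abc$, and let $o$ be the order of $p$ modulo the prime-to-$p$ part of $M$. Theorem \ref{t:comp} and Proposition \ref{p:gen} allow classes which are not semisimple. The former shows that $\Fr_p^o$ fixes every component of the finitely many varieties $\cU(C)$ which arise from $T$. The latter then shows that, for $\ell$ not dividing $o$, whether $X(p^\ell)$ is a quotient of $T$ depends only on $\ell\bmod o$.
\end{remk}

\begin{remk}
The proof of Theorem \ref{t:main} applies without change to the Fuchsian groups $\langle x_1,\dots,x_r: x_i^{a_i}=x_1\cdots x_r=1\rangle$, with $p_0$ depending also on $r$. It also applies to epimorphisms with torsion-free kernel: one keeps only those $\cU_s$ for which each $s_i$ has order exactly $a_i$ in $\Ga$.
\end{remk}

\end{document}
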